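# Carleson embeddings in UMD spaces, and vector-valued Calderón–Zygmund theory on product spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Journé's multiparameter Calderón–Zygmund operators are bounded on $L^p(Y)$, $1<p<\infty$, whenever $Y$ is a UMD space with Pisier's property $(\alpha)$. The number of parameters is arbitrary, no paraproducts are assumed to vanish, and no larger class of Banach spaces is possible. This removes the lattice hypothesis from a theorem of Hytönen, Martikainen and Vuorinen. The main step is the $R$-boundedness of all product paraproducts, which we prove on products of spaces of homogeneous type. As a complement, we show that every UMD space has the Rademacher maximal function property.

## 1. Introduction

We prove three groups of results for functions with values in a Banach space $Y$: (1) Carleson embedding theorems that require only the UMD property, (2) estimates for paraproducts on products of spaces of homogeneous type, and (3) an extension of Journé's multiparameter $T(1)$ theorem to the largest possible class of spaces $Y$. The third is our goal, and the first two are the means.

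In one parameter, Figiel [Fi] proved that Calderón–Zygmund operators extend to $L^p(Y)$ when $Y$ is a UMD space, and this condition is necessary by Bourgain's theorem [Bo]. The scalar theory in several parameters is due to Journé [J], and it rests on the product BMO space of Chang and Fefferman [CF]. For vector-valued functions a second necessary condition appears, namely Pisier's property $(\alpha)$; see [La]. The problem is whether these two conditions suffice for all operators covered by Journé's $T(1)$ theorem.

They suffice for convolution and pseudodifferential operators [HP], and for operators whose paraproduct parts vanish; see [HMV, AMV]. For general bi-parameter operators, Hytönen, Martikainen and Vuorinen [HMV] proved boundedness, and even $R$-boundedness, when $Y$ is a UMD *function lattice*. Related operator-valued results are in [DO]. To our knowledge, the problem has remained open without the lattice hypothesis.

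The difficulty lies in the paraproducts, and it has two sources. A general Banach space has no absolute value, so averages of $f$ cannot be dominated by a lattice maximal function. In one parameter stopping times offer a way around this, but they are not available for rectangles. Moreover, the partial paraproducts contain infinitely many unrelated BMO symbols, which must be handled simultaneously.

Our setting for paraproducts is that of Kairema, Li, Pereyra and Ward [KLPW]. They describe product BMO through Haar coefficients and the duality of two sequence spaces. They then prove structure theorems by sorting the pieces of a continuous object among finitely many adjacent dyadic systems. We use the sequence duality to split the symbol of a dyadic paraproduct into two simpler ones, and the sorting to extend our estimates from dyadic to smooth paraproducts. The three parts of the argument are as follows.

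(1) We show that the Stein–Bourgain inequality for conditional expectations remains true when the averages are taken against arbitrary densities that are normalized in $L^r$, for large $r$ (Theorem 3.1). A scalar weight, built from the Carleson sequence alone, then gives the product Carleson embedding in every UMD space (Theorem 4.1). No maximal function of a $Y$-valued function is used.

(2) We factor each product Carleson sequence into two sequences, each of which is uniformly Carleson in one group of variables (Theorem 4.2). It follows that all paraproducts, including the mixed ones, form an $R$-bounded family on $L^p(X_1\times\dots\times X_n;Y)$ when $Y$ is UMD with $(\alpha)$ (Theorem 5.2).

(3) Combining this with the representation theorems of Martikainen [Ma] and Ou [Ou], we solve the problem in any number of parameters. The Calderón–Zygmund operators of norm at most one form an $R$-bounded family on $L^p(Y)$ for every UMD space $Y$ with $(\alpha)$ (Theorem 6.1).

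An earlier approach to vector-valued Carleson embeddings uses the Rademacher maximal function of Hytönen, McIntosh and Portal [HMP]. Its boundedness was known for spaces of type 2, UMD lattices and noncommutative $L^p$ spaces, and was left open for general UMD spaces; see [HMP, Ke]. Our main theorem does not need it. We prove it separately, in one parameter, as a complement (Theorem 7.1).

Several of our devices are classical. Lemma 3.2 uses a hole-filling iteration, and a version of it for constant vectors on a probability space goes back to Maurey and Pisier; see [HV]. The weights in Section 4 come from Rubio de Francia's algorithm [RdF] and from Gagliardo's converse to Schur's test [Ga]. Section 7 combines Lépingle's stopping times with the Rademacher–Menshov decomposition.

Section 2 collects facts about dyadic cubes and Gaussian sums. Section 3 contains the inequality of Stein type, and Section 4 the embedding and factorization theorems. We treat paraproducts in Section 5, singular integrals in Section 6, and the Rademacher maximal function in Section 7.

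## 2. Dyadic systems and Gaussian sums

Scalars are real. The complex case follows by taking real and imaginary parts. Implicit constants may depend on $Y$, $p$, $n$ and the geometry, but never on the number of functions in a family.

### 2.1. Dyadic cubes and rectangles

Let $(X,\rho,\mu)$ be a space of homogeneous type. A *dyadic system* $\mathscr D=\bigcup_{j\in\mathbb Z}\mathscr D_j$ is a nested sequence of Borel partitions such that
$$B(x_Q,c_1\delta^j)\subset Q\subset B(x_Q,C_1\delta^j),\qquad Q\in\mathscr D_j .$$
A cube carries its generation $j(Q)$ as a label, and $\ell(Q)=\delta^{j(Q)}$. By doubling, there is $D\ge1$ such that the parent of $Q$ has measure at most $D\mu(Q)$. We write $\mathbb E_j$ for the conditional expectation given $\mathscr D_j$, and $\Delta_j=\mathbb E_{j+1}-\mathbb E_j$. We use two facts from [KLPW, Sections 2 and 4]; the second originates in [HK].

**(D1)** For $f\in L^2$, $\mathbb E_jf\to f$ almost everywhere as $j\to\infty$. The Haar functions $h_Q$ of a cube $Q$ are supported in $Q$, constant on its children and of mean zero, and $|h_Q|\lesssim\mu(Q)^{-1/2}$.

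**(D2)** There are finitely many *adjacent* dyadic systems $\mathscr D^1,\dots,\mathscr D^T$ with the following property. For every ball $B(x,r)$, one of them contains a cube $Q$ with $B(x,r)\subset Q\subset B(x,Cr)$ and $\ell(Q)\simeq r$.

From now on $X=X_1\times\dots\times X_n$ is a product of such spaces, each with a dyadic system, and $\mu$ is the product measure. A *rectangle* is a product of cubes. For $A\subset\{1,\dots,n\}$, let $X_A$ be the product of the factors indexed by $A$, and let $\mathscr D_A$ be its family of rectangles. The space $X_\emptyset$ is a point of mass one.

We write $\langle f\rangle_R$ for the average of $f$ over $R$, and put $\mathbb E_Rf=\langle f\rangle_R1_R$ and $\langle f,\phi\rangle=\int f\phi\,d\mu$. The dyadic strong maximal operator $M$ is bounded on $L^s$ for $1<s<\infty$, by iteration of Doob's inequality.

### 2.2. Carleson sequences

For a scalar sequence $\beta=(\beta_R)$ indexed by rectangles, put
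$$\|\beta\|_{\mathcal C}^2=\sup_{0<\mu(\Omega)<\infty}\frac1{\mu(\Omega)}\sum_{R\subset\Omega}\beta_R^2\,\mu(R).$$
By outer regularity, it is enough to take $\Omega$ open. Thus $b$ lies in dyadic product BMO when the normalized Haar coefficients $\mu(R)^{-1/2}\langle b,h_R\rangle$ have finite $\mathcal C$-norm.

Part (ii) of the next lemma is the duality inequality of [KLPW, Section 5]. We include a short proof.

**Lemma 2.1.** *Let $\beta$ be finitely supported, with $\|\beta\|_{\mathcal C}\le1$. Then*

(i) $\displaystyle\sum_R\beta_R^2c_R\,\mu(R)\le\int\sup_Rc_R1_R\,d\mu$ *for all numbers $c_R\ge0$;*

(ii) $\displaystyle\sum_R|\beta_Ra_R|\,\mu(R)\lesssim\Big\|\Big(\sum_Ra_R^21_R\Big)^{1/2}\Big\|_{L^1}$ *for all numbers $a_R$.*

*Proof.* For (i), apply the Carleson condition to the union of the rectangles with $\beta_R\neq0$ and $c_R>\lambda$, and integrate in $\lambda$.

For (ii), keep only the rectangles with $\beta_Ra_R\ne0$. Put $s=(\sum a_R^21_R)^{1/2}$ and $w_R=\langle s^{1/2}\rangle_R^2$. By (i),
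$$\sum\beta_R^2w_R\,\mu(R)\le\|M(s^{1/2})\|_2^2\lesssim\|s\|_1.$$
Jensen's inequality gives $w_R^{-1}\le\langle s^{-1}\rangle_R$, so $\sum a_R^2w_R^{-1}\mu(R)\le\|s\|_1$. Now apply the Cauchy–Schwarz inequality. ∎

### 2.3. Gaussian sums

Let $Y$ be a UMD space and $1<p<\infty$. For vectors $y_k\in Y$ and functions $f_k\in L^p(X;Y)$, put
$$|(y_k)|_\gamma=\Big(\mathbf E\Big\|\sum_k\gamma_ky_k\Big\|^2\Big)^{1/2},\qquad \|(f_k)\|_p=\big\|\,|(f_k(\cdot))|_\gamma\big\|_{L^p(X)},$$
where the $\gamma_k$ are independent standard Gaussian variables. For countable families we take the supremum over finite subfamilies.

The space $Y$ is reflexive and $K$-convex and has finite cotype, and $Y^*$ is UMD. In particular, Gaussian and Rademacher sums are comparable. We denote the duality of $Y$ and $Y^*$ by $[\cdot,\cdot]$. The following facts can be found in [HNVW, Chapters 4, 6 and 7].

**(G1)** For scalars $c_k$ and $c_{kl}$,
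$$|(c_ky_k)|_\gamma\le\sup_k|c_k|\cdot|(y_k)|_\gamma,\qquad |(c_{kl}y_k)_{k,l}|_\gamma=\Big|\Big(\big(\textstyle\sum_lc_{kl}^2\big)^{1/2}y_k\Big)_k\Big|_\gamma .$$

**(G2)** We have $\sum_k|[y_k,y_k^*]|\le|(y_k)|_\gamma|(y_k^*)|_\gamma$, and
$$\|(f_k)\|_p\simeq\sup\Big\{\sum_k\int[f_k,g_k]\,d\mu:\ \|(g_k)\|_{p'}\le1\Big\}.$$

**(G3)** For all sufficiently large $q<\infty$ and all pairwise disjoint index sets $A_t$,
$$\sum_t|(y_k)_{k\in A_t}|_\gamma^q\lesssim|(y_k)|_\gamma^q .$$
This is the cotype inequality in the space of $Y$-valued square-integrable random variables.

**(G4)** (Stein–Bourgain.) For arbitrary rectangles $R_k$, $\|(\mathbb E_{R_k}f_k)\|_p\lesssim\|(f_k)\|_p$. The same holds for averages in any subset of the variables. This follows from the one-parameter inequality by Fubini's theorem.

The space $Y$ has *property $(\alpha)$* if
$$|(y_{kl})_{k,l}|_\gamma\simeq\Big(\mathbf E\Big\|\sum_{k,l}\gamma_k\gamma_l'y_{kl}\Big\|^2\Big)^{1/2},$$
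where $(\gamma'_l)$ is an independent copy of $(\gamma_k)$. For UMD spaces this property passes to $Y^*$ and to $L^p(Y)$.

Apply the UMD inequality in one variable to $\sum_k\gamma_kf_k$, use $(\alpha)$, and repeat in the other variables. This gives:

**(G5)** If $Y$ has $(\alpha)$, then $\|(\Delta^A_{\mathbf j}f_k)_{k,\mathbf j}\|_p\lesssim\|(f_k)\|_p$. Here $\mathbf j\in\mathbb Z^A$, and $\Delta_{\mathbf j}^A$ is the product over $s\in A$ of the operators $\Delta_{j_s}$ acting in the variable $x_s$.

A family of operators on a space $Z$ is *$R$-bounded* if $|(T_kz_k)|_\gamma\le C|(z_k)|_\gamma$ for all finite choices of operators $T_k$ from the family. For $Z=L^p(X;Y)$ this is equivalent to $\|(T_kf_k)\|_p\lesssim\|(f_k)\|_p$.

## 3. Stein's inequality with unbounded densities

The aim of this section is the following improvement of (G4).

**Theorem 3.1.** *Let $Y$ be a UMD space and $1<p<\infty$. There is $r\in[p',\infty)$ such that*
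$$\|(\mathbb E_{R_k}(u_kf_k))\|_p\lesssim\|(f_k)\|_p$$
*for all rectangles $R_k$ and all scalar functions $u_k$ with $\langle|u_k|^r\rangle_{R_k}\le1$.*

The proof depends on a power gain for small subsets of rectangles. These subsets are arbitrary, and need not be adapted to any filtration.

**Lemma 3.2.** *There is $\theta>0$ with the following property. If $0<\eta\le1$, $F_k\subset R_k$ and $\mu(F_k)\le\eta\mu(R_k)$, then*
$$\|(1_{F_k}y_k)\|_p\lesssim\eta^\theta\|(1_{R_k}y_k)\|_p\qquad\text{for all }y_k\in Y.$$

*Proof.* We may assume that $\eta<1$. First let $n=1$.

Put $\lambda_t=(2D)^t\eta$, and let $N$ be the largest integer with $\lambda_N<1$. Let $\mathcal P_k^0=\{R_k\}$. For $1\le t\le N$, let $\mathcal P_k^t$ consist of the maximal descendants $P$ of $R_k$ with $\mu(F_k\cap P)\ge\lambda_t\mu(P)$. Write $G_k^t$ for the union of the cubes in $\mathcal P_k^t$. These sets decrease in $t$, and by (D1) the set $G_k^N$ contains $F_k$ up to a null set.

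By maximality, $\mu(F_k\cap P)\le D\lambda_t\mu(P)$ for $P\in\mathcal P_k^t$. For $t<N$ it follows that
$$\mu(P\cap G_k^{t+1})\le\lambda_{t+1}^{-1}\mu(F_k\cap P)\le\tfrac12\mu(P).$$
Hence $H_k^t=G_k^t\setminus G_k^{t+1}$ fills at least half of each $P\in\mathcal P_k^t$.

Put $a_t=\|(1_{G_k^t}y_k)\|_p$. For fixed $k$ the cubes $P\in\mathcal P_k^t$ are disjoint. So (G1) and (G4) give
$$a_t=\|(1_Py_k)_{k,P}\|_p\le2\big\|\big(\mathbb E_P(1_{P\cap H_k^t}y_k)\big)_{k,P}\big\|_p\lesssim\|(1_{H_k^t}y_k)_k\|_p .\tag{3.1}$$

Fix $s<N$ and a point $x$. The index sets $\{k:x\in H_k^t\}$, $s\le t<N$, are disjoint subsets of $\{k:x\in G_k^s\}$. Apply (G3) at each $x$ with an exponent $q\ge p$, and then use Minkowski's inequality. Together with (3.1), this yields
$$\sum_{t=s}^{N-1}a_t^q\le C_0a_s^q .$$

The sequence $a_t$ is nonincreasing. If $L\ge2^qC_0$ is a fixed integer, we conclude that $a_{s+L}\le a_s/2$ whenever $s+L\le N$. Thus $a_N\le2^{1-N/L}a_0$. Since $(2D)^{N+1}\eta\ge1$, this proves the case $n=1$.

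For $n>1$ we use induction. Write $R_k=Q_k\times R_k'$. Let $S_k$ be the set of $x_1\in Q_k$ for which the section of $F_k$ at $x_1$ has measure greater than $\eta^{1/2}\mu(R_k')$. Then $\mu(S_k)\le\eta^{1/2}\mu(Q_k)$.

For the sets $S_k\times R_k'$, fix the last $n-1$ variables and apply the case $n=1$. For the sets $F_k\setminus(S_k\times R_k')$, fix $x_1$ and apply the induction hypothesis. In both cases the relative measure is at most $\eta^{1/2}$. Integrating in the fixed variables proves the lemma with a smaller $\theta$. ∎

*Proof of Theorem 3.1.* Take $\theta$ from Lemma 3.2 for $Y^*$ and $p'$, and choose $r\ge p'$ with $r\theta>1$. Put
$$F_k^0=\{x\in R_k:|u_k|\le2\},\qquad F_k^l=\{x\in R_k:2^l<|u_k|\le2^{l+1}\}\quad(l\ge1).$$
Then $\mu(F_k^l)\le2^{-lr}\mu(R_k)$. For $g_k\in L^{p'}(X;Y^*)$, the lemma, (G1) and (G4) give
$$\|(u_k\mathbb E_{R_k}g_k)\|_{p'}\lesssim\sum_{l\ge0}2^{l}2^{-lr\theta}\|(\mathbb E_{R_k}g_k)\|_{p'}\lesssim\|(g_k)\|_{p'} .$$
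Since $\int[\mathbb E_{R_k}(u_kf_k),g_k]=\int[f_k,u_k\mathbb E_{R_k}g_k]$, the theorem follows from (G2). ∎

## 4. Embedding and factorization theorems for Carleson sequences

All Carleson sequences in this section are finitely supported. In the first theorem each function has its own sequence, and property $(\alpha)$ is not needed.

**Theorem 4.1.** *Let $Y$ be a UMD space and $1<p<\infty$. Suppose that $\|\beta^k\|_{\mathcal C}\le1$ for every $k$, and that $u_{k,R}$ are scalar functions with $|u_{k,R}|\le1$. Then*
$$\big\|\big(\beta_R^k\,\mathbb E_R(u_{k,R}f_k)\big)_{k,R}\big\|_p\lesssim\|(f_k)\|_p .$$

The second theorem is purely scalar. Let $A$ and $B$ be complementary subsets of $\{1,\dots,n\}$, and write rectangles as $R=I\times J$ with $I\in\mathscr D_A$ and $J\in\mathscr D_B$.

**Theorem 4.2.** *If $\|\beta\|_{\mathcal C}\le1$, then there are finitely supported sequences $\beta',\beta''\ge0$ with $|\beta_R|=\beta_R'\beta_R''$ and*
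$$\sup_I\big\|(\beta'_{I\times J})_J\big\|_{\mathcal C(X_B)}\lesssim1,\qquad\sup_J\big\|(\beta''_{I\times J})_I\big\|_{\mathcal C(X_A)}\lesssim1 .$$

*Proof of Theorem 4.1.* Let $r$ be as in Theorem 3.1. We first attach a scalar weight to a single sequence $\beta$ with $\|\beta\|_{\mathcal C}\le1$. For $h\ge0$, define
$$Uh=\sum_R\beta_R^2\langle h\rangle_R1_R,\qquad Vh=Uh+(M(h^r))^{1/r}.$$
Lemma 2.1(i) gives $\int g\,Uh\le\int Mg\,Mh$ for $g\ge0$. Hence $V$ is bounded on $L^{2r}$, with a bound $C_0$ independent of $\beta$. It is also monotone and countably subadditive.

Choose a strictly positive $h_0\in L^{2r}$, and put
$$W=\sum_{m\ge0}(2C_0)^{-m}V^mh_0,\qquad W_R=\langle W^r\rangle_R^{1/r}.$$
Then $0<W<\infty$ and $VW\le2C_0W$ almost everywhere. In particular, $W_R\le2C_0W$ almost everywhere on $R$, so $W_R\le2C_0\langle W\rangle_R$. We obtain the pointwise estimate
$$\sum_R\beta_R^2W_R1_R\le2C_0\,UW\le4C_0^2\,W.\tag{4.1}$$

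Let $W^k$ be the weight attached to $\beta^k$, and write
$$\beta_R^k\,\mathbb E_R(u_{k,R}f_k)=\mathbb E_R(v_{k,R}\,c_{k,R}\,f_k),$$
where
$$v_{k,R}=u_{k,R}\,(W^k/W_R^k)^{1/2},\qquad c_{k,R}=\beta_R^k\,(W_R^k/W^k)^{1/2}\,1_R .$$
The definition of $W_R^k$ gives $\langle|v_{k,R}|^r\rangle_R\le1$, and (4.1) gives $\sum_Rc_{k,R}^2\le4C_0^2$. By Theorem 3.1 and (G1),
$$\|(\mathbb E_R(v_{k,R}c_{k,R}f_k))_{k,R}\|_p\lesssim\|(c_{k,R}f_k)_{k,R}\|_p\le2C_0\|(f_k)\|_p .\qquad∎$$

*Proof of Theorem 4.2.* We may assume that $\beta\ge0$. Let $I$ and $J$ range over the finitely many factors of rectangles in the support of $\beta$.

Consider the Hilbert spaces of families $u=(u_I)$ in $L^2(X_B)$ and $v=(v_J)$ in $L^2(X_A)$, with norms
$$\|u\|^2=\sum_I\mu(I)\|u_I\|_2^2,\qquad\|v\|^2=\sum_J\mu(J)\|v_J\|_2^2 .$$
The positive operators
$$(Tv)_I=\sum_J\beta_{I\times J}\langle v_J\rangle_I1_J,\qquad(T^*u)_J=\sum_I\beta_{I\times J}\langle u_I\rangle_J1_I$$
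are adjoint to each other. Their bilinear form is $\sum_R\beta_R\,\mu(R)\langle u_I\rangle_J\langle v_J\rangle_I$. By Lemma 2.1(ii), its absolute value is at most a constant times
$$\int\Big(\sum_I1_I(x_A)\,Mu_I(x_B)^2\Big)^{1/2}\Big(\sum_J1_J(x_B)\,Mv_J(x_A)^2\Big)^{1/2}d\mu\lesssim\|u\|\,\|v\| .$$
So the operator $\mathbf T(u,v)=(Tv,T^*u)$ has norm at most a constant $C_0$.

Apply $\sum_{m\ge0}(2C_0)^{-m}\mathbf T^m$ to a strictly positive pair. This gives a strictly positive pair $(u,v)$ with $Tv\le2C_0u$ and $T^*u\le2C_0v$. Define
$$(\beta'_{I\times J})^2=\beta_{I\times J}\frac{\langle v_J\rangle_I}{\langle u_I\rangle_J},\qquad(\beta''_{I\times J})^2=\beta_{I\times J}\frac{\langle u_I\rangle_J}{\langle v_J\rangle_I}.$$
Then $\beta=\beta'\beta''$. Fix $I$ and $\Omega\subset X_B$. Since $1/\langle u_I\rangle_J\le\langle1/u_I\rangle_J$, we have
$$\sum_{J\subset\Omega}(\beta'_{I\times J})^2\mu(J)\le\int_\Omega\frac{(Tv)_I}{u_I}\,d\mu\le2C_0\,\mu(\Omega).$$
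The estimate for $\beta''$ is symmetric. ∎

## 5. Paraproducts on product spaces of homogeneous type

We treat dyadic and smooth paraproducts together. Fix $0<\tau<1$, $\kappa\ge C_1$ and $\eta>0$.

**Definition 5.1.** Let $Q$ be a cube in one of the factors, and let $|\phi|\le1/\mu(Q)$.

(i) The function $\phi$ is a *dyadic bump* on $Q$ if it vanishes outside $Q$. It is *cancellative* if, in addition, $\int\phi=0$ and
$$|\phi-\mathbb E_{j(Q)+m}\phi|\le\tau^m/\mu(Q)\qquad(m\ge0).$$

(ii) The function $\phi$ is a *smooth bump* on $Q$ if it vanishes outside $B(x_Q,\kappa\ell(Q))$. It is *cancellative* if, in addition, $\int\phi=0$ and
$$|\phi(x)-\phi(y)|\le\mu(Q)^{-1}\big(\rho(x,y)/\ell(Q)\big)^\eta .$$

A bump on a rectangle is a tensor product of bumps on its sides. It is *$A$-cancellative* if the factors indexed by $A$ are cancellative.

Let $A$ and $B$ be complementary subsets of $\{1,\dots,n\}$. A *dyadic* (or *smooth*) *paraproduct of type $A$* is an operator
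$$\Pi f=\sum_R\beta_R\,\mu(R)\,\langle f,\phi_R\rangle\,\psi_R,\qquad\|\beta\|_{\mathcal C}\le1,\tag{5.1}$$
where $\phi_R$ is an $A$-cancellative and $\psi_R$ is a $B$-cancellative dyadic (or smooth) bump on $R$.

By (D1), a constant multiple of $\mu(Q)^{-1/2}h_Q$ is a cancellative dyadic bump. Thus (5.1) includes the standard paraproduct $\sum_R\langle b,h_R\rangle\langle f\rangle_Rh_R$ with $b$ in dyadic product BMO, and all its partial adjoints.

**Theorem 5.2.** *Let $Y$ be a UMD space with property $(\alpha)$, and let $1<p<\infty$. The dyadic and smooth paraproducts form an $R$-bounded family on $L^p(X;Y)$.*

The series (5.1) is understood weakly. We will show that its bilinear form converges absolutely.

### 5.1. Dyadic paraproducts

Each of the two factors from Theorem 4.2 is handled by the next estimate.

**Proposition 5.3.** *Let $Y$ and $p$ be as in Theorem 5.2, and let $\phi_{k,R}$ be $A$-cancellative dyadic bumps on $R$. Suppose that the sequences $b^k$ are finitely supported, and that $\|(b^k_{I\times J})_J\|_{\mathcal C(X_B)}\le1$ for all $k$ and $I$. Then*
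$$\big\|\big(b_R^k\,\langle f_k,\phi_{k,R}\rangle1_R\big)_{k,R}\big\|_p\lesssim\|(f_k)\|_p .$$

*Proof.* A cancellative bump on a cube of generation $j$ has the uniformly convergent Haar expansion $\phi=\sum_{m\ge0}\Delta_{j+m}\phi$. Moreover,
$$\langle f,\Delta_{j+m}\phi\rangle=\langle\Delta_{j+m}f,\ \phi-\mathbb E_{j+m}\phi\rangle .$$
Use this in each variable in $A$. If $R=I\times J$ and $\mathbf j(I)$ lists the generations of the sides of $I$, we get
$$\langle f_k,\phi_{k,R}\rangle1_R=\sum_{\mathbf m\in\mathbb N^A}\tau^{|\mathbf m|}\,\mathbb E_R\big(u^{\mathbf m}_{k,R}F^{\mathbf m}_{k,I}\big),$$
where
$$|u^{\mathbf m}_{k,R}|\le1,\qquad F^{\mathbf m}_{k,I}=1_{I\times X_B}\,\Delta^A_{\mathbf j(I)+\mathbf m}f_k .$$
It suffices to obtain a bound that is uniform in $\mathbf m$, so we drop $\mathbf m$ from the notation.

Write $\mathbb E_R=\mathbb E_I\mathbb E_J$ and remove $\mathbb E_I$ by (G4). Then fix $x_A$ and apply Theorem 4.1 on $X_B$, to the family of functions indexed by the pairs $(k,I)$. (If $B=\emptyset$, use (G1) instead.) Integrating in $x_A$, we find that
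$$\big\|\big(b_R^k\,\mathbb E_R(u_{k,R}F_{k,I})\big)_{k,R}\big\|_p\lesssim\big\|\big(b_R^k\,\mathbb E_J(u_{k,R}F_{k,I})\big)_{k,I,J}\big\|_p\lesssim\|(F_{k,I})_{k,I}\|_p .$$
Each point of $X_A$ lies in exactly one $I$ with given generations. Hence the last norm is at most $\|(\Delta^A_{\mathbf j}f_k)_{k,\mathbf j}\|_p$, and (G5) completes the proof. ∎

*Proof of Theorem 5.2 for dyadic paraproducts.* There are finitely many types, so we fix $A$. Let $\Pi_k$ have data $\beta^k$, $\phi_{k,R}$ and $\psi_{k,R}$, and suppose first that each $\beta^k$ is finitely supported.

Factor $|\beta^k_R|=\beta'^{\,k}_R\beta''^{\,k}_R$ by Theorem 4.2. For $g_k\in L^{p'}(X;Y^*)$, (G2) and Hölder's inequality give
$$\begin{aligned}
&\sum_{k,R}|\beta_R^k|\,\mu(R)\,\big|[\langle f_k,\phi_{k,R}\rangle,\langle g_k,\psi_{k,R}\rangle]\big|\\
&\qquad\le\big\|\big(\beta'^{\,k}_R\langle f_k,\phi_{k,R}\rangle1_R\big)_{k,R}\big\|_p\ \big\|\big(\beta''^{\,k}_R\langle g_k,\psi_{k,R}\rangle1_R\big)_{k,R}\big\|_{p'}\\
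&\qquad\lesssim\|(f_k)\|_p\,\|(g_k)\|_{p'} .
\end{aligned}\tag{5.2}$$
In the last step we applied Proposition 5.3 to the first factor. We applied it to the second factor in $Y^*$, with $A$ and $B$ interchanged.

By monotone convergence, (5.2) holds for general $\beta^k$. Since $L^p(X;Y)$ is reflexive, each $\Pi_k$ is a bounded operator, and (G2) gives the $R$-bound. ∎

### 5.2. Smooth paraproducts

The smooth case follows from a dyadic structure theorem for paraproducts. The sorting in its proof is the one applied to rectangle atoms in [KLPW, Section 6].

**Proposition 5.4.** *Every smooth paraproduct is a linear combination of dyadic paraproducts of the same type, each associated with a product of adjacent systems. The number of terms, the coefficients and the parameter $\tau<1$ are controlled by $\kappa$, $\eta$ and the geometry.*

*Proof.* We first work in one factor. For each cube $Q$, use (D2) to choose $t(Q)$ and a cube $Q^*\in\mathscr D^{t(Q)}$ such that
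$$Q\subset B(x_Q,\kappa\ell(Q))\subset Q^*,\qquad\ell(Q^*)\simeq\ell(Q),\qquad\mu(Q^*)\simeq\mu(Q).$$
By doubling, only boundedly many cubes $Q$ share the same pair $(t(Q),Q^*)$. We may therefore divide the cubes into finitely many classes, on each of which $t$ is constant and $Q\mapsto Q^*$ is injective.

A smooth bump $\phi$ on $Q$ is a bounded multiple of a dyadic bump on $Q^*$. A descendant of $Q^*$ that lies $m$ generations below it has diameter $\lesssim\delta^m\ell(Q)$. If $\phi$ is cancellative, it follows that, in the system $\mathscr D^{t(Q)}$,
$$|\phi-\mathbb E_{j(Q^*)+m}\phi|\lesssim\delta^{m\eta}/\mu(Q^*).$$
So cancellative smooth bumps become cancellative dyadic bumps, with $\tau=\delta^\eta$.

Now sort the rectangles by the classes of their sides. Within one class, put $\beta^*_{R^*}=\beta_R\,\mu(R)/\mu(R^*)$, and put $\beta^*=0$ on all other rectangles of that product of adjacent systems. Since $R\subset R^*$,
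$$\sum_{R^*\subset\Omega}(\beta^*_{R^*})^2\mu(R^*)\le\sum_{R\subset\Omega}\beta_R^2\,\mu(R)\le\mu(\Omega).$$
Thus the part of (5.1) that belongs to this class is a bounded multiple of a dyadic paraproduct. ∎

The classes do not depend on the paraproduct. Proposition 5.4 and (5.2) therefore complete the proof of Theorem 5.2.

## 6. The multiparameter $T(1)$ theorem in UMD spaces

In this section $X=\mathbb R^{d_1}\times\dots\times\mathbb R^{d_n}$ with Lebesgue measure.

**Theorem 6.1.** *Let $Y$ be a UMD space with property $(\alpha)$, let $n\ge1$, and let $1<p<\infty$. Every $n$-parameter Calderón–Zygmund operator extends boundedly to $L^p(X;Y)$. The operators with $\|T\|_{CZ}\le1$ form an $R$-bounded family on this space.*

The class of operators is defined inductively, for a fixed exponent $\sigma\in(0,1]$. A $0$-parameter operator is a scalar, and its norm is its absolute value. For $n\ge1$, we write $\|T\|_{CZ}\le1$ if the following two conditions hold.

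(a) $T$ and all its partial adjoints have norm at most $1$ on $L^2(X)$.

(b) For each $s$ there is a kernel $K_s(x,y)$, defined for $x\neq y$ in $\mathbb R^{d_s}$, whose values are $(n-1)$-parameter operators in the other variables. For disjointly supported test functions $f_s$ and $g_s$,
$$\langle T(f_s\otimes f),g_s\otimes g\rangle=\iint g_s(x)f_s(y)\langle K_s(x,y)f,g\rangle\,dx\,dy .$$
Moreover, $\|K_s(x,y)\|_{CZ}\le|x-y|^{-d_s}$, and for $|x-x'|\le|x-y|/2$,
$$\|K_s(x,y)-K_s(x',y)\|_{CZ}+\|K_s(y,x)-K_s(y,x')\|_{CZ}\le\frac{|x-x'|^\sigma}{|x-y|^{d_s+\sigma}} .$$

These are the operators that satisfy the hypotheses of Journé's $T(1)$ theorem. They also satisfy the hypotheses of [Ma] and [Ou]; see [GH, Ou] for the comparison.

### 6.1. Model operators

Fix a product dyadic grid, a set $S\subset\{1,\dots,n\}$ and $\mathbf i,\mathbf j\in\mathbb N^S$. A *model operator* of complexity $(\mathbf i,\mathbf j)$ has the form
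$$Uf=\sum_{K\in\mathscr D_S}\sum_{I,J}\frac{|I|^{1/2}|J|^{1/2}}{|K|}\;h_J\otimes\Pi_{KIJ}\langle f,h_I\rangle_S .$$
Here $I,J\subset K$ run over the rectangles with $\ell(I_s)=2^{-i_s}\ell(K_s)$ and $\ell(J_s)=2^{-j_s}\ell(K_s)$. The functions $h_I$ and $h_J$ are tensor products of the usual mean-zero Haar functions, each of a fixed pattern. The pairing is taken in the variables in $S$.

Each $\Pi_{KIJ}$ is a paraproduct (5.1) in the remaining variables, built from the bumps $|Q|^{-1/2}h_Q$ and $1_Q/|Q|$. If no variables remain, it is a number in $[-1,1]$. Thus the model operators comprise shifts, partial paraproducts and full paraproducts.

We quote two results.

**Theorem 6.2** ([Ma] for $n=2$; [Ou] in general). *There are $c,C>0$ and a random product dyadic grid $\mathscr D^\omega$ with the following property. If $\|T\|_{CZ}\le1$, then for $f,g\in L^2(X)$,*
$$\langle Tf,g\rangle=C\,\mathbf E_\omega\sum_{\mathbf i,\mathbf j\in\mathbb N^n}2^{-c(|\mathbf i|+|\mathbf j|)}\langle U^\omega_{\mathbf i\mathbf j}f,g\rangle,$$
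*where $U^\omega_{\mathbf i\mathbf j}$ is a sum of boundedly many model operators on $\mathscr D^\omega$ of complexity at most $(\mathbf i,\mathbf j)$.*

**Theorem 6.3** ([HH]). *Let $Z$ be a UMD space, and let the operators $T_{KIJ}$ on $Z$ belong to a family with $R$-bound $\Lambda$. Then the one-parameter shift of complexity $(i,j)$,*
$$f\mapsto\sum_K\sum_{I,J}\frac{|I|^{1/2}|J|^{1/2}}{|K|}\,h_J\,T_{KIJ}\langle f,h_I\rangle,$$
*has norm at most $C(1+i+j)\Lambda$ on $L^p(\mathbb R^d;Z)$. The constant $C$ depends only on $p$, $d$ and the UMD constant of $Z$.*

**Proposition 6.4.** *Under the hypotheses of Theorem 6.1, the model operators with a given grid, set $S$ and complexity are $R$-bounded on $L^p(X;Y)$. The bound is at most $C\prod_{s\in S}(1+i_s+j_s)$.*

*Proof.* We may fix the Haar patterns, since there are finitely many. We use induction on $|S|$. For $S=\emptyset$ the claim is Theorem 5.2.

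Otherwise choose $s\in S$, and let $Z$ be the $Y$-valued $L^p$ space in the variables other than $x_s$. This is a UMD space with $(\alpha)$. A model operator is a shift in $x_s$, as in Theorem 6.3, whose coefficients are model operators on $Z$ associated with $S\setminus\{s\}$. By induction, these coefficients lie in a family $\mathcal T$ with $R$-bound
$$\Lambda\lesssim\prod_{t\in S\setminus\{s\}}(1+i_t+j_t).$$

Let $U_1,\dots,U_m$ be model operators, and give $Z^m$ the norm $|\cdot|_\gamma$. The UMD constant of this space is bounded independently of $m$. By property $(\alpha)$, the diagonal operators on $Z^m$ with entries in $\mathcal T$ have $R$-bound $\lesssim\Lambda$.

The operator $\operatorname{diag}(U_1,\dots,U_m)$ is a shift with such diagonal coefficients. Theorem 6.3 bounds its norm on $L^p(\mathbb R^{d_s};Z^m)$ by $C(1+i_s+j_s)\Lambda$. This is the required $R$-bound. ∎

### 6.2. Proof of Theorem 6.1

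Let $\|T_k\|_{CZ}\le1$, and let $f_k$ and $g_k$ be simple functions with values in $Y$ and $Y^*$. By bilinearity, Theorem 6.2 applies to each $\int[T_kf_k,g_k]$. The random grid is the same for all $k$.

For fixed $\omega$, $\mathbf i$ and $\mathbf j$, group the model operators according to $S$ and complexity, and apply Proposition 6.4 and (G2). This gives
$$\Big|\sum_k\int[T_kf_k,g_k]\Big|\lesssim\sum_{\mathbf i,\mathbf j}2^{-c(|\mathbf i|+|\mathbf j|)}(1+|\mathbf i|+|\mathbf j|)^{3n}\,\|(f_k)\|_p\|(g_k)\|_{p'} .$$
The series converges. The theorem follows from (G2) and the density of simple functions. ∎

**Remark 6.5** (Sharpness). For $n\ge2$, both hypotheses on $Y$ are needed even for uniform boundedness. This is known, and we recall the reason.

A Riesz transform in one variable belongs to our class, and its boundedness on $L^p(Y)$ forces the UMD property [Bo, HNVW].

Next, let $P_k$ be the Fourier multiplier $\varphi(2^{-k}\xi)$. Here $\varphi$ is smooth and radial, supported in $\{3/4<|\xi|<4/3\}$, and equal to $1$ near the unit sphere. The operators $\sum_{k,l}a_{kl}P_k\otimes P_l\otimes\mathrm{Id}$ with $|a_{kl}|\le1$ have uniformly bounded $CZ$ norms. Apply them, after complexification, to
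$$\zeta(x)\sum_{k,l}\varepsilon_k\varepsilon_l'\,e^{2\pi i(2^kx_{1,1}+2^lx_{2,1})}y_{kl},$$
where $\zeta$ is a Schwartz function with compact spectrum and the indices $k,l$ are large. Averaging over the random signs gives
$$\mathbf E\Big\|\sum a_{kl}\varepsilon_k\varepsilon'_ly_{kl}\Big\|^p\lesssim\mathbf E\Big\|\sum\varepsilon_k\varepsilon'_ly_{kl}\Big\|^p .$$
This is the original form of property $(\alpha)$.

**Remark 6.6** (Mixed norms). For $n=2$, Theorem 6.1 also holds on the spaces $L^q(\mathbb R^{d_1};L^p(\mathbb R^{d_2};Y))$, $1<q<\infty$, that are considered in [HMV].

Indeed, put $Z=L^p(\mathbb R^{d_2};Y)$. The operator $\operatorname{diag}(T_1,\dots,T_m)$ is bounded on $L^p(\mathbb R^{d_1};Z^m)$, uniformly in $m$. By the case $n=1$ of the theorem, its kernel in $x_1$ satisfies the standard estimates in the operator norm of $Z^m$. The Benedek–Calderón–Panzone theorem [BCP] then gives the bound for every $q$.

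## 7. The Rademacher maximal function

We return to one parameter. For a set $T\subset Y$, put
$$\mathcal R(T)=\sup\Big\{|(c_ky_k)|_\gamma:\ y_k\in T,\ \sum c_k^2\le1\Big\}.$$
Up to an equivalence of random sums, the Rademacher maximal function of [HMP] is
$$M_{\mathcal R}f(x)=\mathcal R\{\mathbb E_jf(x):j\in\mathbb Z\}.$$

**Theorem 7.1.** *If $Y$ is a UMD space and $1<p<\infty$, then $\|M_{\mathcal R}f\|_{L^p}\lesssim\|f\|_{L^p(X;Y)}$ for every dyadic system on a space $X$ of homogeneous type.*

By (G1), the vectors in the definition of $\mathcal R$ may be taken distinct, and $\mathcal R$ is unchanged if we add $0$ and $-T$ to $T$. Also $\mathcal R(T+T')\le\mathcal R(T)+\mathcal R(T')$.

If $\sum c_k^2\le1$, then separating the coefficients with $|c_k|>\eta$ from the others gives
$$|(c_ky_k)|_\gamma\le\eta^{-1}\max_k\|y_k\|+\eta\,|(y_k)|_\gamma.$$
Optimizing in $\eta$, we obtain
$$\mathcal R\{y_k\}\le2\Big(\max_k\|y_k\|\cdot|(y_k)|_\gamma\Big)^{1/2}.\tag{7.1}$$

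**Lemma 7.2.** *Let $f_0,\dots,f_N$ be a $Y$-valued martingale on a probability space, with $\|f_j\|\le1$. Then $\|\mathcal R\{f_j\}\|_{L^r}\le C_{r,Y}$ for $1<r<\infty$.*

*Proof.* Set $f_\infty=f_N$. For $m\ge0$, define stopping times by $\tau_0^m=0$ and
$$\tau^m_{l+1}=\min\{j>\tau_l^m:\ \|f_j-f_{\tau_l^m}\|>2^{1-m}\},\qquad\min\emptyset=\infty .$$
A UMD space is superreflexive. By [Pi], there is therefore $q<\infty$ such that $\sum\|d_l\|_q^q\lesssim\|\sum d_l\|_q^q$ for all $Y$-valued martingale differences $d_l$. Hence the expected number of finite $\tau_l^m$ is $\lesssim2^{mq}$.

Let $\pi_m(j)$ be the last $\tau_l^m\le j$. Then $\pi_0(j)=0$, and at each point $f_{\pi_m(j)}=f_j$ for large $m$. Thus
$$\mathcal R\{f_j\}\le1+\sum_{m\ge1}\mathcal R(T_m),\qquad T_m=\{f_{\pi_m(j)}-f_{\pi_{m-1}(j)}:0\le j\le N\}.$$

Fix $m\ge1$. List the distinct finite times $\tau_l^m$ and $\tau_l^{m-1}$ in order, as $\sigma_0<\dots<\sigma_{N_m}$, and put $\sigma_l=\infty$ for $l>N_m$. These are stopping times, and $\mathbf EN_m\lesssim2^{mq}$. For each $s\ge0$, the vectors
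$$d_{s,l}=f_{\sigma_{(l+1)2^s}}-f_{\sigma_{l2^s}},\qquad l\ge0,$$
are martingale differences. By the UMD property, $G_s=|(d_{s,l})_l|_\gamma$ satisfies $\|G_s\|_r\lesssim1$.

An element of $T_m$ has the form $\pm(f_{\sigma_b}-f_{\sigma_a})$ with $a\le b\le N_m$. By the definition of $\pi_m$ and $\pi_{m-1}$, we have $\|f_i-f_{\sigma_a}\|\le2^{2-m}$ for $\sigma_a\le i\le\sigma_b$.

The interval $[a,b)$ is a disjoint union of dyadic intervals of integers, with at most two of each length $2^s\le N_m$. The corresponding vectors $d_{s,l}$ have norm at most $2^{3-m}$. By (7.1),
$$\mathcal R(T_m)\lesssim2^{-m/2}\sum_{s\ge0}1_{\{N_m\ge2^s\}}\,G_s^{1/2}.$$
Hölder's and Markov's inequalities now give
$$\|\mathcal R(T_m)\|_r\lesssim2^{-m/2}\sum_{s\ge0}\min(1,2^{mq-s})^{1/(2r)}\lesssim m\,2^{-m/2},$$
which is summable in $m$. ∎

*Proof of Theorem 7.1.* By monotone convergence, it suffices to treat $f_j=\mathbb E_jf$ for $j_0\le j\le j_1$, on a single cube $Q_0$ of generation $j_0$ on which $f$ is not zero. Put
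$$w_j=\mathbb E_j\|f\|,\qquad\Omega_k=\{x\in Q_0:\max_jw_j>2^k\},\qquad\nu_k=\min\{j:w_j>2^k\}\wedge j_1.$$
Let $k_0$ be the largest integer with $w_{j_0}>2^{k_0}$. Then $\Omega_{k_0}=Q_0$, and
$$f_j=f_{j_0}+\sum_{k\ge k_0}(f_{j\wedge\nu_{k+1}}-f_{j\wedge\nu_k}).$$

The $k$th martingale in this sum vanishes outside $\Omega_k$. It is bounded by $C2^k$, because $w_{j+1}\le Dw_j$. Let $h_k$ be its Rademacher maximal function. Applying Lemma 7.2 on each stopping cube of $\Omega_k$ gives
$$\|h_k\|_{2p}\lesssim2^k\mu(\Omega_k)^{1/(2p)}.$$

For $s\ge0$, it follows from the Cauchy–Schwarz inequality that
$$\Big\|\sum_kh_k1_{\Omega_{k+s}\setminus\Omega_{k+s+1}}\Big\|_p^p\lesssim\sum_k2^{kp}\mu(\Omega_k)^{1/2}\mu(\Omega_{k+s})^{1/2}\le2^{-sp/2}\sum_{k\ge k_0}2^{kp}\mu(\Omega_k).$$
By Doob's inequality, the last sum is $\lesssim\|f1_{Q_0}\|_p^p$. The term $f_{j_0}$ obeys the same bound. Taking $p$th roots and summing over $s$ completes the proof. ∎
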